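\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\setlist[enumerate]{label=(\roman*),itemsep=1pt}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\tspn}{\textsc{TSPN}}

\title{On the Approximability of TSP\\ with Connected Neighborhoods in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the traveling salesman problem with neighborhoods (\tspn), the input consists of $n$ connected
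polygons in the plane, and we seek a shortest tour that meets all of them. An
$O(\log n)$-approximation has been known for three decades [Mata and Mitchell, 1995]. Constant ratios
are known for disjoint regions, for regions of similar size, and for disks. Whether a constant ratio is
possible in general has remained open, with a lower bound of only $2-\eps$ [Safra and Schwartz, 2006].

We show that the answer is no, unless $\mathsf P=\NP$. This holds even if all regions are convex,
and also if all regions are rectilinear staircases. Moreover, we determine the best possible ratio
almost exactly. We give a polynomial time $O(\log n/\log\log n)$-approximation algorithm for arbitrary
connected regions, and we prove that it is optimal up to a factor of $(\log\log\log n)^{O(1)}$ under
the Exponential Time Hypothesis. For convex regions we give an $O(\sqrt{\log n})$-approximation, and we
rule out a ratio of $(\log n)^{1/4-\eps}$ unless $\NP$ has quasi-polynomial time algorithms. For
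rectilinear polygons with a constant number $k$ of edges, the best possible ratio is $\Theta(k)$.
\end{abstract}

\section{Introduction}\label{sec:intro}

In many geometric covering problems we are given polygons in the plane, and we have to serve all of
them with line segments of minimum total length. The classical problem of this kind is the
\emph{traveling salesman problem with neighborhoods} (\tspn), introduced by Arkin and
Hassin~\cite{AH94}. Here the segments must form a closed tour, and a polygon, also called a
\emph{region}, is served if the tour meets it. For example, a region can be the area in which a client
is willing to meet the salesman, or the area from which a sensor can be read.

For $n$ arbitrary connected regions, Mata and Mitchell~\cite{MM95} gave an $O(\log n)$-approximation
algorithm, see also~\cite{GL99,EFS09}. To our knowledge this ratio has not been improved. Constant
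ratios were found for regions of comparable diameter~\cite{DM03}, for disjoint fat convex
regions~\cite{dB05}, for arbitrary disjoint regions~\cite{Mit10}, and for arbitrary
disks~\cite{DT17}. Safra and Schwartz~\cite{SS06} ruled out constant ratios for \emph{disconnected}
regions. For connected regions in the plane they proved a lower bound of $2-\eps$. The main open
question in this line of work is whether connected regions admit an $O(1)$-approximation.

The picture is much clearer for the \textsc{Stabbing} problem, in which the segments are horizontal,
need not be connected, and must cut through the polygons. Khan, Subramanian, Widmann, and
Wiese~\cite{KSWW24} asked for which polygons this problem is easier than \textsc{Set Cover}. They
considered \emph{$k$-shapes}, which are stacks of $k$ rectangles. They gave a quasi-polynomial time
approximation scheme (QPTAS) for shapes that satisfy an \emph{hourglass condition}, an
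$O(k)$-approximation for all $k$-shapes, and a lower bound of $\Omega(\log n)$ for unbounded $k$.

Their lower bound exploits that the wide parts of a polygon are useless for stabbing it, so the polygon
behaves like a disconnected set. A tour, in contrast, may use every point of a region, and a single
closed curve serves all regions that it cuts. Hence their reduction does not carry over. Is \tspn{}
strictly easier than \textsc{Set Cover}? Does it admit a constant ratio, at least for hourglass shapes
or for convex polygons? In this paper, we answer these questions.

\subsection{Our contribution}

We prove that it is $\NP$-hard to approximate \tspn{} within any constant factor. This is true already
for \emph{staircases}, i.e., unions of rectangles with a common top right corner
(Theorem~\ref{thm:stair}). Staircases satisfy the hourglass condition. Thus, the condition that yields
a QPTAS for \textsc{Stabbing} does not even yield a constant ratio for tours.

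On the other hand, \tspn{} \emph{is} easier than \textsc{Set Cover}, though only slightly. We present a
polynomial time $O(\log n/\log\log n)$-approximation algorithm for arbitrary connected regions
(Theorem~\ref{thm:general}). Under the Exponential Time Hypothesis (ETH), we show that for some
constant $c$ no polynomial time algorithm achieves the ratio
\[
 O\left(\frac{\log n}{\log\log n\cdot(\log\log\log n)^{c}}\right),
\]
again already for staircases. More generally, our algorithm computes an $O(r)$-approximation in time
$2^{O(n^{1/r})}$ times a polynomial. For constant $r$, we show that this trade-off is optimal under
ETH, up to the constant in the ratio.

Our reduction starts from hypergraph vertex cover, like the one in~\cite{SS06}. A gadget places the
vertices slightly above a base line and represents each hyperedge by a region. A small cover
corresponds to a few short detours from the line. If there is no small cover, then the gadget costs
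about as much as a second copy of the line. One gadget gives only a constant gap, since the line itself
must be paid for. The key idea is to let \emph{many gadgets of very different sizes share one line}.
They occupy disjoint bands above it. In the no-case we pay once per band, while in the yes-case we pay
for the line only once.

Our lower bound extends even to \emph{convex} polygons (Theorem~\ref{thm:convexhard}). A convex region
that is close to a line at two points is close to it everywhere in between, so the base line must now
bend at every scale. Bending by an angle $\theta$ increases its length only by $O(\theta^2)$, but it
increases the cost in the no-case by an amount linear in $\theta$. This rules out all constant ratios
unless $\mathsf P=\NP$, and the ratio $(\log n)^{1/4-\eps}$ unless $\NP$ has quasi-polynomial time
algorithms. The same quadratic effect also helps algorithmically. Using the traveling salesman theorem
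of Jones~\cite{Jon90}, we obtain an $O(\sqrt{\log n})$-approximation for convex regions
(Theorem~\ref{thm:convex}). So convex regions are strictly easier than connected ones. We leave open
which exponent in $[1/4,1/2]$ is the right one.

Finally, we give an $O(k)$-approximation for rectilinear polygons with at most $k$ edges
(Theorem~\ref{thm:k}), and we prove a matching lower bound of $\Omega(k)$ for constant $k$.

\subsection{Other related work}

Mitchell~\cite{Mit07} gave a PTAS for \tspn{} with disjoint fat regions. An extension of his constant
ratio for disjoint regions to overlapping convex regions was announced in~\cite{Mit10}. By
Theorem~\ref{thm:convexhard}, the ratio of such an extension cannot be independent of the number of
vertices of the regions, unless $\mathsf P=\NP$.

\textsc{Stabbing} was introduced for rectangles by Chan, van Dijk, Fleszar, Spoerhase, and
Wolff~\cite{CDFSW18}, who gave an $O(1)$-approximation. This was followed by a QPTAS~\cite{EGSV21} and
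a PTAS~\cite{KSW22}. For stabbing with a minimum number of lines, tight thresholds were recently
obtained by Elbassioni, Gajjala, and Ray~\cite{EGR26}.

Several of our tools are standard. Selecting well-separated regions greedily by size is common in the
literature on \tspn, see e.g.~\cite{dB05,Mit10,DT17}. Our tiles form a truncated Whitney decomposition.
Layers at geometrically decreasing distances appear in the lower bound of Alon and Azar for online
Steiner trees~\cite{AA93}. Curves that bend slightly at every scale are the standard examples for the
theorem of Jones. Our hypergraphs are obtained from PCPs by decoding covers into short lists, in the
tradition of Lund and Yannakakis~\cite{LY94}. We need instances with few sets and very many elements, a
regime considered before by Nelson~\cite{Nel07}.

\section{Preliminaries}\label{sec:prelim}

A \emph{region} is a closed, bounded, connected polygon with rational vertices, possibly degenerate.
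Regions may overlap. Lengths are Euclidean. For convenience, the norm $\|\cdot\|$, the distance $\dist$,
and the diameter $d(P)$ of a region $P$ refer to the maximum norm. All squares are axis-parallel. We
write $s(W)$ for the side length of a square $W$, and $3W$ for the concentric square of side $3s(W)$.
Logarithms are binary.

\begin{definition}
An instance of \tspn{} is a set of $n$ regions. The goal is to find a shortest closed curve that meets
every region. We denote its length by $\OPT$.
\end{definition}

A \emph{network} $\cN$ is a connected union of finitely many segments, and $|\cN|$ is its length. An
optimal tour is a network, and every network $\cN$ can be traversed by a tour of length at most
$2|\cN|$. We therefore work with networks. In particular, all our results hold also if one asks for a
tree instead of a tour. We often use that a network $\cN$ meets $O(|\cN|/\sigma+1)$ cells of a grid with
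spacing $\sigma$.

\begin{definition}
A \emph{staircase} with $k$ steps is a union of at most $k$ axis-parallel rectangles that have the same
top right corner.
\end{definition}

A staircase with $k$ steps has at most $2k+2$ edges. Cutting it horizontally gives a stack of at most
$k$ right-aligned rectangles whose widths increase from bottom to top. Hence it is a $k$-shape that
satisfies the hourglass condition of~\cite{KSWW24}.

We use ETH in the following form: \textsc{3Sat} on formulas of size $\nu$ cannot be decided in time
$2^{O(\sqrt\nu)}$. This is weaker than the usual statement.

\section{Sublogarithmic approximation for connected regions}\label{sec:general}

In this section, we present our algorithm for arbitrary regions. It first builds a short network that
comes close to every region. What remains is a weighted set cover problem, whose sets are squares near
this network. We reuse these two steps in Section~\ref{sec:special}.

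We compute a smallest square $B$ that meets all regions (see Appendix~\ref{app:general}). If it is a
single point, then we are done. Otherwise we translate and scale the instance so that $B=[0,1]^2$. Then
$\OPT\ge1$.

\begin{lemma}[Skeleton]\label{lem:skeleton}
In polynomial time we can compute a network $\Gamma$ with $\partial B\subseteq\Gamma\subseteq B$ and
$|\Gamma|=O(\OPT)$ such that every region $P$ that is disjoint from $\Gamma$ lies in the interior of
$B$, has $d(P)\ge1/n$, and satisfies $\dist(z,\Gamma)\le5d(P)$ for all $z\in P$.
\end{lemma}

We call a region \emph{pending} if it is disjoint from $\Gamma$, and we assume that there is one. For
the analysis, let $\cN^*$ consist of $\Gamma$, an optimal tour, and a segment of length at most $1$ that
joins them. This is a network of length $O(\OPT)$.

To \emph{buy} a square $W$ means to add $\partial W$ and a shortest segment from $\partial W$ to
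$\Gamma$ to our solution. We buy only squares with $\dist(W,\Gamma)\le22s(W)$, so this costs $O(s(W))$.
If a region $P$ meets $W$ and $s(W)<d(P)$, then $P$ meets $\partial W$ because it is connected. In this
case buying $W$ serves $P$.

Let $\lambda$ be the power of two in $(\frac1{4n},\frac1{2n}]$, and let $\mu\in[\lambda,\frac12]$ be a
power of two. Starting with $B$, we split a square $W$ into four equal squares as long as $s(W)>\mu$ and
$\dist(W,\Gamma)\le10s(W)$. We call the resulting squares \emph{tiles} and denote their set by
$\cW_\mu$. There are $O(n^2)$ tiles.

\begin{lemma}[Tiles]\label{lem:tiles}
The tiles in $\cW_\mu$ have the following properties.
\begin{enumerate}
\item Every point of a tile $W$ is within distance $22s(W)$ of $\Gamma$.
\item If a pending region $P$ with $d(P)>\mu$ meets a tile $W$, then $s(W)<d(P)$.
\item The tiles that meet $\cN^*$ have total side length $O(\OPT)$.
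\end{enumerate}
\end{lemma}

Let $r\ge1$, and let $\Delta$ be the smallest power of two with $\Delta\ge\max\{2,n^{1/(2r)}\}$. For each
$\mu\in\{\lambda,\lambda\Delta,\lambda\Delta^2,\dots\}$ with $\mu\le\frac12$, we form the \emph{class} of
all pending regions $P$ with $\mu<d(P)\le\Delta\mu$. There are $O(r)$ classes, and they contain all
pending regions. We serve each class at cost $O(\OPT)$ as follows.

Take a grid with spacing $\Delta\mu$, and assign each region of the class to a grid cell that it meets.
Call a tile of $\cW_\mu$ \emph{relevant} for a cell if it meets a region assigned to this cell. By
Lemma~\ref{lem:tiles}(ii), a relevant tile lies in the block of $5\times5$ cells around that cell.
Hence each cell has at most $25\Delta^2$ relevant tiles, and each tile is relevant for at most $25$
cells.

For each cell we enumerate all sets of relevant tiles. Among those that meet all assigned regions, we
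buy one of minimum total side length. By Lemma~\ref{lem:tiles}(ii) this serves the assigned regions. One
of the candidates is the set of relevant tiles that meet $\cN^*$. So by Lemma~\ref{lem:tiles}(iii), the
total cost over all cells is $O(\OPT)$. There are at most $n$ cells with assigned regions, and we
enumerate $2^{O(\Delta^2)}$ sets for each. For $r=\log n/\log\log n$ we have $n^{1/r}=\log n$, and this
number is polynomial.

\begin{theorem}\label{thm:general}
For every $r\ge1$ there is an $O(r)$-approximation algorithm for \tspn{} whose running time is
$2^{O(n^{1/r})}$ times a polynomial in the input size. In particular, there is a polynomial time
$O(\log n/\log\log n)$-approximation algorithm.
\end{theorem}

\section{Better ratios if regions are convex or have few edges}\label{sec:special}

In this section, we improve the ratio for two classes of regions. In both cases we start with the
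skeleton $\Gamma$ and use the tiles in $\cW_\lambda$. Note that every pending region has $d(P)>\lambda$.

\subsection{Convex regions}

We would like to serve each region near its point that is closest to $\Gamma$. This can be a bad choice
if the optimal tour visits the region far away from that point, at a place that is also close to
$\Gamma$. But then a convex region contains a long segment with both ends close to $\Gamma$. The next
lemma cuts all such segments in advance. Intuitively, $\Gamma$ is almost straight at most places and
scales, and there a few short transversal cuts suffice. Let $L:=\log(1/\lambda)+1=O(\log n)$.

\begin{lemma}[Cutting all chords]\label{lem:chords}
Let $\eta\in(0,1]$ be rational. In polynomial time we can extend $\Gamma$ to a network $\Gamma'$ of
length $O((\sqrt L+\eta L)\cdot|\Gamma|)$ that meets every segment $ab\subseteq B$ with
\[
 \|a-b\|\ge\lambda\qquad\text{and}\qquad \dist(a,\Gamma),\ \dist(b,\Gamma)\le\eta\|a-b\|.
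\]
\end{lemma}

We apply the lemma with $\eta:=1/\lceil\sqrt L\rceil$, so $|\Gamma'|=O(\sqrt L\cdot\OPT)$. For each
region $P$ that is disjoint from $\Gamma'$, we compute a point $a_P\in P$ that is closest to $\Gamma$.
Consider the complete quadtree of $B$ down to side length $\lambda$, and fix a leaf that contains $a_P$.
A square $S$ on the path from this leaf to the root is a \emph{candidate} for $P$ if
\[
 \dist(a_P,\Gamma)/22\le s(S)<d(P).
\]
Buying a candidate serves $P$. We buy a set of squares of minimum total side length that contains a
candidate for each such $P$. The candidates of a region form a path towards the root. Hence we can find
this set by a dynamic program with one entry for each pair of a node and its lowest bought ancestor.

\begin{lemma}\label{lem:candidates}
There is a set of squares of total side length $O(\OPT/\eta)$ that contains a candidate for every convex
region that is disjoint from $\Gamma'$.
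\end{lemma}

\begin{proof}
Let $P$ be such a region, let $b\in P\cap\cN^*$, and let $W\in\cW_\lambda$ be a tile that contains $b$.
Write $w=s(W)$. By Lemma~\ref{lem:tiles} we have $w<d(P)$ and
$\dist(a_P,\Gamma)\le\dist(b,\Gamma)\le22w$. The segment $a_Pb$ lies in $P$, so $\Gamma'$ does not meet
it. By Lemma~\ref{lem:chords} this implies $\|a_P-b\|<22w/\eta$.

Let $\sigma$ be the smallest power of two with $\sigma\ge w$ and $\sigma\ge\|a_P-b\|/2$. Then $\sigma=w$
or $\sigma<\|a_P-b\|$. In both cases $\sigma<d(P)$ and $\sigma\le22w/\eta$. So the square of side
$\sigma$ on the path of $a_P$ is a candidate for $P$, and it is within distance $2\sigma$ of $W$. We
select it and charge it to $W$. For each $\sigma$, the tile $W$ is charged for $O(1)$ distinct squares.
Summing over $\sigma$, it is charged $O(w/\eta)$ in total. Since $W$ meets $\cN^*$,
Lemma~\ref{lem:tiles}(iii) completes the proof.
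\end{proof}

\begin{theorem}\label{thm:convex}
There is a polynomial time $O(\sqrt{\log n})$-approximation algorithm for \tspn{} with convex regions.
\end{theorem}

\subsection{Rectilinear regions with few edges}

Now suppose that each region is rectilinear and has at most $k$ edges. We scale a fractional solution by
$k$, as is done for \textsc{Stabbing} in~\cite{KSWW24}. Here we regard the tiles as half-open, so that
they are pairwise disjoint. Consider the linear program
\[
 \min\sum_{W\in\cW_\lambda}s(W)\,x_W\qquad\text{s.t.}\qquad
 \sum_{W:\,W\cap\partial P\ne\emptyset}x_W\ge1\quad\text{for all pending }P,\qquad x\ge0 .
\]
The network $\cN^*$ meets each pending region $P$ and is not contained in it, so it meets $\partial P$.
By Lemma~\ref{lem:tiles}(iii), an optimal solution $x$ has value $O(\OPT)$. Each pending region has an
edge such that the tiles meeting this edge have total $x$-value at least $1/k$. We select one such edge
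per region. Then $kx$ is a fractional cover of the selected edges by tiles. We round it with the
following result, which builds on the work of Varadarajan~\cite{Var10}.

\begin{theorem}[Chan, Grant, K\"onemann, and Sharpe~\cite{CGKS12}]\label{thm:cgks}
Consider a class of weighted set cover instances with the following property. For every subfamily of $m$
sets and every $j\ge1$, the elements that lie in exactly $j$ of these sets define only $O(m\,j^{O(1)})$
distinct $j$-tuples of sets. Then a fractional cover can be rounded in randomized polynomial time to an
integral cover whose cost is larger by a factor of $O(1)$.
\end{theorem}

We apply the theorem separately to the horizontal and to the vertical edges. To check its assumption,
sweep a horizontal line over any $m$ tiles. The left-to-right list of the tiles that meet the line
changes by $2m$ insertions and deletions. Each of them creates at most $j$ new runs of $j$ consecutive
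tiles, and the tiles met by a horizontal edge form a run. So there are at most $2mj$ tuples. Vertical
edges are symmetric. We buy the tiles of both covers. By Lemma~\ref{lem:tiles}(ii) this serves all
pending regions.

\begin{theorem}\label{thm:k}
There is a randomized polynomial time $O(k)$-approximation algorithm for \tspn{} with rectilinear regions
that have at most $k$ edges each.
\end{theorem}

\section{Hardness of approximation}\label{sec:hard}

In this section, we prove our lower bounds.

\begin{theorem}\label{thm:stair}
There are constants $c,c'>0$ such that the following holds for \tspn{} with staircases.
\begin{enumerate}
\item For every constant $r\ge1$, it is $\NP$-hard to compute an $r$-approximation. Under ETH, this is
impossible even in time $2^{O(n^{c'/r})}$ times a polynomial in the input size.
\item For every $\eps>0$, there is no polynomial time $(\log n)^{1-\eps}$-approximation, unless $\NP$ has
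quasi-polynomial time algorithms.
\item Under ETH, there is no polynomial time algorithm with ratio
$O\bigl(\log n/(\log\log n\cdot(\log\log\log n)^{c})\bigr)$.
\item For every sufficiently large constant $k$, it is $\NP$-hard to compute a $c'k$-approximation for
staircases with $k$ steps.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:convexhard}
It is $\NP$-hard to approximate \tspn{} with convex regions within any constant factor. For every
$\eps>0$, there is no polynomial time $(\log n)^{1/4-\eps}$-approximation for this case, unless $\NP$ has
quasi-polynomial time algorithms.
\end{theorem}

We reduce from vertex cover in a hypergraph $H=(V,E)$ with $M=|V|$ vertices. We assume that $E$ and all
its members are nonempty. The \emph{rank} of $H$ is the largest size of a hyperedge. A \emph{cover} is a
set of vertices that meets every hyperedge. Let $\tau(H)\in(0,1]$ be the size of a smallest cover divided
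by $M$.

\subsection{Stacking gadgets of many sizes}

We first describe what the two constructions have in common. Fix an integer $T\ge1$, a slope
$\kappa\in(0,1]$, and an integer $\Delta\ge60M/\kappa$. For each \emph{level} $t\ge1$ let
\[
 s_t:=\Delta^{-t},\qquad \delta_t:=\frac{s_t}{6M},\qquad h_t:=\kappa\delta_t .
\]
By the choice of $\Delta$ we have $5s_{t+1}\le h_t/2$. We divide $[0,1]$ into intervals of length $s_t$,
which we call the \emph{cells} of level $t$. Every cell of the levels $1,\dots,T$ receives its own copy
of $H$.

\begin{definition}[Layout]\label{def:layout}
A \emph{layout} of $H$ with parameters $T,\kappa$ consists of continuous piecewise linear functions
$F_1,\dots,F_T\colon[0,1]\to\R$ and, for each cell $I$ of each level $t\le T$, of numbers $x_{I,v}$ for
$v\in V$ and regions $P_{I,e}$ for $e\in E$, such that the following holds.
\begin{enumerate}[label=(L\arabic*)]
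\item $|F_{t'}(x)-F_t(x)|\le2s_{t+1}$ for all $x$ and all $t'>t$.
\item $\int_0^1F_t'(x)^2\,dx\le1$, and the slopes of $F_t$ within one cell of level $t$ differ by at
most $2$.
\item Any two of the numbers $x_{I,v}$, $v\in V$, differ by at least $\delta_t$.
\item For each $v\in e$, the region $P_{I,e}$ contains the \emph{tip} $(x_{I,v},F_t(x_{I,v})+h_t)$.
\item For each point $(x,y)\in P_{I,e}$, the number $x$ lies in the middle third of $I$, and
\[
 h_t+\kappa\cdot\min_{v\in e}|x-x_{I,v}|\ \le\ y-F_t(x)\ \le\ 2s_t .
\]
\end{enumerate}
\end{definition}

Intuitively, $F_t$ is the base curve as seen at the resolution of level $t$. By (L5), a region comes
close to this curve only near its tips. The regions $P_{I,e}$ form our \tspn{} instance.

\begin{lemma}[Stacking]\label{lem:stack}
For every layout of $H$ with parameters $T,\kappa$, we have
\[
 \frac{\kappa T\cdot\tau(H)}{264}\ \le\ \OPT\ \le\ 3+\kappa T\cdot\tau(H).
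\]
\end{lemma}

\begin{proof}
For the upper bound, take the graph of $F_T$. By (L2) and the Cauchy--Schwarz inequality, its length is
at most $\sqrt2$. Fix a smallest cover. In each cell, join the tips of its vertices to the graph by
vertical segments. By (L4) this network meets all regions. By (L1) each segment of level $t$ has length
at most $2h_t$. So each level contributes at most $\tau(H)M\cdot2h_t/s_t=\kappa\tau(H)/3$. Doubling the
network gives the bound.

For the lower bound, let $\cN$ be a network that meets all regions. Let $u_t(x,y):=y-F_t(x)$. For a cell
$I$ of level $t$ define the open \emph{zone}
\[
 Z_I:=\{(x,y): x\in\operatorname{int}I,\ \ h_t/2<u_t(x,y)<3s_t\}.
\]
By (L5) it contains all regions $P_{I,e}$. The zones are pairwise disjoint. This is clear within one
level, and by (L1) each point in a zone of a level $t'>t$ satisfies $u_t<3s_{t+1}+2s_{t+1}\le h_t/2$.

Call a cell of level $t$ \emph{good} if all slopes of $F_t$ in it have absolute value at most $4$. In any
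other cell all slopes have absolute value more than $2$, by (L2). Again by (L2), the good cells of each
level therefore have total length at least $1/2$. Hence it suffices to show that every good cell $I$ of
level $t$ satisfies
\begin{equation}\label{eq:zone}
 |\cN\cap Z_I|\ \ge\ \frac{\tau(H)Mh_t}{22}\ =\ \frac{\kappa\,\tau(H)\,s_t}{132}.
\end{equation}

On $I\times\R$ the function $u_t$ is $5$-Lipschitz with respect to the Euclidean distance. Consider the
connected components $C$ of $\cN\cap Z_I$ that meet some region $P_{I,e}$. Since $\cN$ is connected and
also meets other zones, the closure of each $C$ meets the boundary of $Z_I$. If one of them meets the
left, right, or top boundary, then (L5) gives $|C|\ge s_t/5$, and \eqref{eq:zone} holds. So assume that
each of them meets the bottom boundary, where $u_t=h_t/2$.

Let $x_C$ be the $x$-coordinate of some fixed point of $C$, and define
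\[
 U_C:=\{v\in V:|x_{I,v}-x_C|\le6|C|/\kappa\}.
\]
Suppose that $C$ meets $P_{I,e}$ in the point $(x,y)$. By (L5) there is a vertex $v\in e$ with
\[
 5|C|\ \ge\ u_t(x,y)-h_t/2\ \ge\ h_t/2+\kappa|x-x_{I,v}| .
\]
This has two consequences. First, $|x_{I,v}-x_C|\le5|C|/\kappa+|C|\le6|C|/\kappa$, so $U_C$ meets $e$.
Second, $|C|\ge h_t/10$, so (L3) gives
\[
 |U_C|\le\frac{12|C|}{\kappa\delta_t}+1\le\frac{22|C|}{h_t}.
\]
Every region $P_{I,e}$ is met by some component. Thus the union of the sets $U_C$ is a cover of $H$ of
size at most $22\,|\cN\cap Z_I|/h_t$. This proves \eqref{eq:zone}.
\end{proof}

\subsection{Staircases}

For staircases the base curve is a straight line.

\begin{lemma}\label{lem:stair}
Given a hypergraph $H$ of rank $k$ and an integer $p\ge1$, in time $|E|\cdot(2M)^{O(p)}$ we can construct
a \tspn{} instance of staircases with $k$ steps such that $p\,\tau(H)/264\le\OPT\le3+p\,\tau(H)$.
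\end{lemma}

\begin{proof}
Let $T=p$, $\kappa=1$, $\Delta=60M$, and $F_t(x)=-x$ for all $t$. Then (L1) and (L2) hold. Identify $V$
with $\{0,\dots,M-1\}$. For a cell $I$ of level $t$ with middle third $[\alpha,\beta]$, define
$x_{I,v}:=\alpha+v\delta_t<\beta$ and
\[
 P_{I,e}:=\bigcup_{v\in e}\ [x_{I,v},\,\beta]\times[-x_{I,v}+h_t,\,-\alpha+2h_t].
\]
This is a staircase with $k$ steps, and (L3) and (L4) hold. A point $(x,y)$ in the rectangle of $v$
satisfies $h_t+|x-x_{I,v}|\le y+x\le s_t/3+2h_t\le2s_t$, which gives (L5). There are at most $2\Delta^p$
cells, and all coordinates have $O(p\log(2M))$ bits. Now we apply Lemma~\ref{lem:stack}.
\end{proof}

\subsection{Convex polygons}

For convex regions we bend the base curve into a convex arc above each cell. Each region will be the
convex hull of its tips. Its sides stay away from the curve provided that there is a bend between any two
of its tips. We achieve this by a blow-up of the hypergraph.

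Let $H$ have rank $k$, and let $K:=2k$. The hypergraph $H'$ has the vertex set $V\times\{1,\dots,K\}$.
For each $e\in E$ and each injective map $\iota\colon e\to\{1,\dots,K\}$, it has the hyperedge
$\{(v,\iota(v)):v\in e\}$.

\begin{lemma}\label{lem:blowup}
We have $\tau(H)/2\le\tau(H')\le\tau(H)$.
\end{lemma}

Given an integer $p\ge1$, we construct a layout of $H'$, which has $KM$ vertices. We choose
\[
 \theta:=\frac1{pK},\qquad T:=\frac1{\theta^2},\qquad \kappa:=\frac{\theta}{9K},\qquad
 \Delta:=\frac{60KM}{\kappa}.
\]
Note that $\Delta$ is a multiple of $3K$ and that $\kappa T=p/9$. We divide each cell of level $t$ into
$3K$ \emph{pieces} of equal length. Let $f_t$ be the continuous function with $f_t(0)=0$ that has slope
$\theta\cdot(2j-3K-1)/(3K)$ on the $j$-th piece of each cell, and let $F_t:=f_1+\dots+f_t$.

In each cell $I$ of level $t$, we place the $M$ numbers $x_{I,(v,j)}$, $v\in V$, in the middle half of the
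$(K+j)$-th piece, with spacing $\delta_t=s_t/(6KM)$. For each hyperedge $e$ of $H'$, the region $P_{I,e}$
is the convex hull of the tips of its vertices.

\begin{lemma}\label{lem:convexlayout}
This is a layout of $H'$ with parameters $T,\kappa$.
\end{lemma}

The hypergraph $H'$ has at most $|E|K^k$ hyperedges, there are at most $2\Delta^T$ cells, and $k\le M$.
Hence Lemmas~\ref{lem:stack}, \ref{lem:blowup}, and~\ref{lem:convexlayout} give the following.

\begin{lemma}\label{lem:convexred}
Given a hypergraph $H$ of rank $k$ and an integer $p\ge1$, in time $|E|\cdot(2pM)^{O(p^2k^2)}$ we can
construct a \tspn{} instance of convex regions such that $p\,\tau(H)/4752\le\OPT\le3+p\,\tau(H)$.
\end{lemma}

Degenerate regions are not essential. Enlarging each region by a sufficiently small square changes $\OPT$
by an arbitrarily small amount.

\subsection{Choosing the hypergraph}

By Lemmas~\ref{lem:stair} and~\ref{lem:convexred}, we need hypergraphs for which it is hard to tell
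whether $\tau(H)$ is at most $1/p$ or close to a constant. For constant $p$ they are provided by the
following result.

\begin{theorem}[Dinur, Guruswami, Khot, and Regev~\cite{DGKR05}]\label{thm:dgkr}
For all constants $k\ge3$ and $\eps>0$, it is $\NP$-hard to distinguish hypergraphs of rank $k$ with
$\tau(H)\le\frac1{k-1}+\eps$ from those with $\tau(H)\ge1-\eps$.
\end{theorem}

Take $p=k-2$ and a small $\eps$. In the first case both lemmas give $\OPT\le4$, and in the second case
they give $\OPT=\Omega(k)$. This proves Theorem~\ref{thm:stair}(iv), and it proves the $\NP$-hardness of
all constant ratios for staircases and for convex regions.

For the remaining bounds we construct the hypergraph from a PCP. An \emph{$(R,q,\Sigma,\eps)$-verifier}
for \textsc{3Sat} runs in polynomial time and picks one of $R$ random strings uniformly. This string
determines $q$ distinct positions of a proof over the alphabet $\Sigma$ and a set of accepted $q$-tuples
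of symbols. If the formula is satisfiable, then some proof is always accepted. Otherwise, every proof is
accepted with probability at most $\eps$.

\begin{theorem}\label{thm:pcp}
For formulas of size $\nu$, there are $(R,q,\Sigma,\eps)$-verifiers with the following parameters.
\begin{enumerate}[label=(\alph*)]
\item \textup{(Moshkovitz and Raz~\cite{MR10})} Any constant $\eps>0$, with $q=2$, $R=\nu^{1+o(1)}$, and
$|\Sigma|$ depending only on $\eps$.
\item \textup{(Dinur, Harsha, and Kindler~\cite{DHK15})} $\eps=\nu^{-\gamma}$,
$q=\lceil(\log\log\nu)^{c_0}\rceil$, and $R,|\Sigma|\le\nu^{O(1)}$, for some constants $\gamma,c_0>0$.
\end{enumerate}
\end{theorem}

Our constructions raise the number of vertices to a large power, but they are only linear in the number
of hyperedges. The next lemma therefore keeps $M$ small and is generous with $|E|$.

\begin{lemma}\label{lem:hyper}
Consider an $(R,q,\Sigma,\eps)$-verifier and a prime $p$ with $\eps<\frac12(4p)^{-q}$. Let
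$b:=\lceil\log|\Sigma|\rceil+1$. From a formula we can construct a hypergraph $H$ of rank at most $qbp$
with
\[
 M\le qR|\Sigma|p^2\qquad\text{and}\qquad|E|\le(qR)^{q+1}\cdot2^{qb(b+2p)},
\]
in time polynomial in $\nu$ and these bounds. If the formula is satisfiable, then $\tau(H)\le1/p$.
Otherwise $\tau(H)\ge1/(8q)$.
\end{lemma}

Together with Lemma~\ref{lem:stair} or Lemma~\ref{lem:convexred}, this gives a gap of $\Omega(p/q)$ for
\tspn. With verifier~(b) and $\log\nu\le p\le\nu$, the logarithm of the instance size is $O(qp\log\nu)$
for staircases and $O(q^2p^4\log^3\nu)$ for convex regions. Theorems~\ref{thm:stair}
and~\ref{thm:convexhard} now follow by choosing $p$, see Appendix~\ref{app:params}.

\appendix

\section{Missing proofs from Section~\ref{sec:general}}\label{app:general}

\subsection{Computing the square $B$}

Describe a square by its center and its side length, i.e., by a point in $\R^3$. The squares that meet a
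given triangle form a convex polyhedron with $O(1)$ facets. We triangulate all regions. Then the squares
that meet all regions form a closed union of faces of an arrangement of polynomially many planes. A
smallest such square is found among the vertices of this arrangement. An optimal tour fits into a square
of side $\OPT$, so $s(B)\le\OPT$.

\subsection{Proof of Lemma~\ref{lem:skeleton}}

Every region meets $B$ and is connected. So a region that misses $\partial B$ lies in the interior of $B$.
If there is no such region, we take $\Gamma=\partial B$. Otherwise we fix a point $z_P$ in each such
region $P$ and process these regions by nondecreasing diameter. We \emph{keep} $P$ if
$\|z_P-z_{P'}\|>4d(P)$ for every region $P'$ kept before.

For the kept regions $P$, the squares $\{z:\|z-z_P\|\le2d(P)\}$ are pairwise disjoint. If at least two
regions are kept, then the optimal tour meets each kept region $P$ and also leaves its square. So it has
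length at least $d(P)$ in that square, and the diameters of the kept regions sum to at most $\OPT$. The
same bound holds if only one region is kept, since $d(P)\le1\le\OPT$. Hence there is a network of length
$O(\OPT)$ through the points $z_P$ of all kept regions, and their minimum spanning tree has length
$O(\OPT)$.

Let $\Gamma$ consist of this tree, of $\partial B$, and of a segment of length at most $1$ that joins
them. For every region $P$ inside $B$ we have $\dist(z_P,\Gamma)\le4d(P)$, so all points of $P$ are within
distance $5d(P)$ of $\Gamma$. Finally, we join $z_P$ to $\Gamma$ for every such region with $d(P)<1/n$.
This adds length $O(1)=O(\OPT)$. \qed

\subsection{Proof of Lemma~\ref{lem:tiles}}

(i) The square $B$ is split, so every tile $W$ has a parent that was split. The parent has side $2s(W)$ and
distance at most $20s(W)$ from $\Gamma$. Hence all its points are within distance $22s(W)$ of $\Gamma$.

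(ii) This is clear if $s(W)=\mu$. Otherwise $10s(W)<\dist(W,\Gamma)\le5d(P)$ by
Lemma~\ref{lem:skeleton}.

(iii) The network $\cN^*$ meets $O(|\cN^*|/\mu+1)$ tiles of side $\mu$, and their total side length is
$O(\OPT)$. Let $W$ be a larger tile that meets $\cN^*$. Then $\dist(W,\Gamma)>10s(W)$. Since $\cN^*$
contains a path from $W$ to $\Gamma$, it has length at least $s(W)$ inside $3W$. Every point $z\in3W$
satisfies $9s(W)<\dist(z,\Gamma)\le23s(W)$. So $z$ determines $s(W)$ up to $O(1)$ choices,and it lies in $3W$ for only $O(1)$ such tiles $W$. Thus their total side length is $O(|\cN^*|)=O(\OPT)$.
\qed

\section{Missing proofs from Section~\ref{sec:special}}

\subsection{Proof of Lemma~\ref{lem:chords}}

A \emph{dyadic square} is a cell of the grid in $\R^2$ with spacing $2^j$ through the origin, for some
integer $j$. We use the following result.

\begin{theorem}[Jones~\cite{Jon90}]\label{thm:jones}
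Let $\Gamma\subseteq\R^2$ be a connected set of finite length. For a dyadic square $S$, let $\omega(S)$ be
the width of a narrowest strip that contains $\Gamma\cap3S$. Then
$\sum_S\omega(S)^2/s(S)=O(|\Gamma|)$, where the sum ranges over all dyadic squares.
\end{theorem}

Let $\mathcal S$ be the set of dyadic squares $S$ with $2\lambda\le s(S)\le2$ and
$\Gamma\cap3S\ne\emptyset$. There are $L$ possible side lengths. Since $|\Gamma|\ge4$, the squares of each
side length have total side length $O(|\Gamma|)$.

Consider a segment $ab$ as in the lemma. Choose the power of two $\sigma$ with
$\sigma/4<\|a-b\|\le\sigma/2$, and assign $ab$ to a dyadic square $S$ of side $\sigma$ that contains $a$.
The points of $\Gamma$ closest to $a$ and $b$ are within distance $\sigma$ of $a$, so they lie in $3S$.
Therefore $S\in\mathcal S$, and both $a$ and $b$ belong to the compact set
\[
 A_S:=\{z:\dist(z,\Gamma\cap3S)\le\eta\sigma/2\}.
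\]

Now fix $S\in\mathcal S$ with side $\sigma$. We show how to cut all segments assigned to $S$. Among the
lines $y=\alpha x+\beta$ with $|\alpha|\le1$, we find by linear programming one that minimizes the largest
vertical distance to a point of $\Gamma\cap3S$. We do the same with the two axes exchanged, and we take
the better of the two lines. By symmetry, assume that it is a line $\ell$ of the first kind. The center
line of a narrowest strip shows that the distance achieved is some $w_0\le\omega(S)$. Let
$w:=w_0+\eta\sigma$. All points of $A_S$ are within vertical distance $w$ of $\ell$. By convexity, so are
all points of every assigned segment.

\emph{Case 1: $w>\sigma/16$.} We add the boundaries of the $16$ subsquares of $S$ of side $\sigma/4$, and
we join them to $\Gamma$. This costs $O(\sigma)=O(w)$. For an assigned segment $ab$, the point $a$ lies in
one of these subsquares and $b$ lies outside it. So the segment is met.

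\emph{Case 2: $w\le\sigma/16$.} Let $J$ be the set of $x$-coordinates of the points in $A_S$. For each of
the $O(1)$ multiples $\xi$ of $\sigma/8$ in the $x$-range of $3S$, let $\xi^-$ be the largest element of
$J$ with $\xi^-\le\xi$, if there is one. We add the vertical segment at $\xi^-$ that consists of all points
within vertical distance $w$ of $\ell$. It contains a point of $A_S$, so we can join it to $\Gamma$ at cost
$O(\eta\sigma)$. The total cost is $O(w)$.

Let $ab$ be an assigned segment. The $y$-coordinates of $a$ and $b$ differ by at most $2w$ more than their
$x$-coordinates do. Hence the latter differ by at least $\|a-b\|-2w>\sigma/8$, and some $\xi$ lies between
them. Both $x$-coordinates belong to $J$, so $\xi^-$ exists and lies between them as well. Thus $ab$ meets
the vertical segment at $\xi^-$.

In both cases we pay $O(\omega(S)+\eta\,s(S))$ for $S$. The second terms sum to $O(\eta L|\Gamma|)$. By the
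Cauchy--Schwarz inequality and Theorem~\ref{thm:jones},
\[
 \sum_{S\in\mathcal S}\omega(S)\le
 \Bigl(\sum_{S\in\mathcal S}\frac{\omega(S)^2}{s(S)}\Bigr)^{1/2}
 \Bigl(\sum_{S\in\mathcal S}s(S)\Bigr)^{1/2}=O(\sqrt L\cdot|\Gamma|).
\]
Since $|\mathcal S|=O(n^2)$, the construction takes polynomial time. \qed

\section{Missing proofs and details from Section~\ref{sec:hard}}

\subsection{Proof of Lemma~\ref{lem:blowup}}

If $U$ is a cover of $H$, then $U\times\{1,\dots,K\}$ is a cover of $H'$. Conversely, let $U'$ be a
smallest cover of $H'$. Let $U$ be the set of all $v\in V$ that have at least $k$ of their $2k$ copies in
$U'$. Then $|U|\le|U'|/k=2\tau(H')M$. Suppose that $U$ misses a hyperedge $e$. Each of the at most $k$
vertices of $e$ has more than $k$ copies outside $U'$. So we can greedily pick one such copy per vertex,
with distinct second coordinates. This is a hyperedge of $H'$ that $U'$ misses, a contradiction. \qed

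\subsection{Proof of Lemma~\ref{lem:convexlayout}}

The slopes of $f_t$ lie in $[-\theta,\theta]$. Within each cell of level $t$ they are increasing and have
mean zero. So $f_t$ is convex on each such cell, vanishes at its endpoints, and takes values in
$[-\theta s_t,0]$. Summing over the levels $t+1,\dots,t'$ gives (L1).

Since $3K$ divides $\Delta$, each cell of level $t$ lies in a single piece of every earlier level. Thus
$F_{t-1}$ is affine on each cell of level $t$, where $F_0:=0$. It follows that $F_t$ is convex on the cell
and that its slopes there differ by at most $2\theta\le2$. It also follows that
$\int_0^1F_{t-1}'f_t'=0$. By induction,
\[
 \int_0^1(F_t')^2=\sum_{i=1}^t\int_0^1(f_i')^2\le T\theta^2=1,
\]
which proves (L2).

Let $w:=s_t/(3K)$ be the length of a piece. Its middle half has length $w/2=M\delta_t$, so the $M$ numbers
fit into it. Numbers in different pieces differ by at least $w/2\ge\delta_t$. This gives (L3), and (L4)
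holds by definition.

It remains to prove (L5) for a region $P_{I,e}$. Its tips lie above the pieces $K+1,\dots,2K$, which form
the middle third of $I$. They also lie in the halfplane below the line that agrees with $F_{t-1}+h_t$ on
$I$. Hence every point $(x,y)\in P_{I,e}$ has $x$ in the middle third and satisfies
$y-F_t(x)\le h_t+\theta s_t\le2s_t$.

Since $F_t$ is convex on $I$, the lower boundary of $P_{I,e}$ consists of the chords between consecutive
tips. If there is only one tip, there is nothing more to show. Otherwise let $a<a'$ be the $x$-coordinates
of two consecutive tips. They lie in the middle halves of \emph{different} pieces, by the definition of
$H'$. We claim that some endpoint $z$ of a piece satisfies
\[
 \min\{z-a,\ a'-z\}\ge(a'-a)/6 .
\]
If the two pieces are adjacent, take their common endpoint. Then both distances are at least $w/4$, and
$a'-a\le3w/2$. Otherwise $a'-a\ge3w/2$, and we take the endpoint closest to $(a+a')/2$. Its distance from
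this midpoint is at most $w/2\le(a'-a)/3$, which proves the claim.

For $x\in[a,a']$ let $G(x)$ be the height of the chord above $F_t(x)+h_t$. The function $G$ is concave and
vanishes at $a$ and $a'$. At $z$ its slope drops by $2\theta/(3K)=6\kappa$. Let $G_0$ be the function that
vanishes at $a$ and $a'$, is affine on $[a,z]$ and on $[z,a']$, and whose slope drops by $6\kappa$ at $z$.
Then $G-G_0$ is concave and vanishes at both ends, so $G\ge G_0$. The two slopes of $G_0$ have the absolute
values $6\kappa\frac{a'-z}{a'-a}\ge\kappa$ and $6\kappa\frac{z-a}{a'-a}\ge\kappa$. Therefore
$G(x)\ge\kappa\min\{x-a,\ a'-x\}$, which is the lower bound in (L5). \qed

\subsection{Proof of Lemma~\ref{lem:hyper}}

If some random string has no accepted tuple, then the formula is unsatisfiable, and we output a hypergraph
with one vertex and one hyperedge. So assume that this does not happen. Choose the smallest $m\ge1$ with
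$p^m\ge|\Sigma|$, and identify $\Sigma$ with a subset of $\F_p^m$. Note that $p^m\le p|\Sigma|$.

A \emph{slot} is a pair of a random string and one of the $q$ positions that it reads. We say that the slot
\emph{belongs} to this position. The vertices of $H$ are the triples $(a,w,j)$ of a slot $a$, a vector
$w\in\F_p^m$, and a value $j\in\F_p$. Thus $M=qRp^{m+1}\le qR|\Sigma|p^2$.

To define a hyperedge, we choose a random string. Let $v_1,\dots,v_q$ be the positions that it reads. For
each $i$ we choose any slot $a_i$ that belongs to $v_i$, and $b$ vectors $w_{i,1},\dots,w_{i,b}$. A set
\[
 e\subseteq\{(a_i,w_{i,l},j):1\le i\le q,\ 1\le l\le b,\ j\in\F_p\}
\]
is a hyperedge if for every tuple $(\sigma_1,\dots,\sigma_q)$ accepted for this random string, it contains
$(a_i,w_{i,l},\langle w_{i,l},\sigma_i\rangle)$ for some $i$ and $l$. Hyperedges are nonempty and have at
most $qbp$ vertices, and the full set on the right is always a hyperedge. The number of sets to be tested
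is at most
\[
 R\cdot(qR)^q\cdot(p|\Sigma|)^{qb}\cdot2^{qbp}\le(qR)^{q+1}\cdot2^{qb(b+2p)},
\]
and each test runs through at most $|\Sigma|^q\le2^{qb}$ tuples.

\emph{Completeness.} Let $\pi$ be a proof that is always accepted. Select the vertex
$(a,w,\langle w,\pi(v)\rangle)$ for every position $v$, every slot $a$ that belongs to $v$, and every $w$.
These are $M/p$ vertices, and they meet every hyperedge by definition.

\emph{Soundness.} Let $U$ be a cover with $|U|<M/(8q)$. Call a slot \emph{light} if $U$ contains at most a
quarter of its $p^{m+1}$ vertices. Fewer than $R/2$ slots are not light. Hence more than half of the random
strings are \emph{good}, meaning that each position they read has a light slot.

For each position $v$ that has a light slot, fix one such slot $a(v)$. Let $\Lambda_v$ be the set of all
$\sigma\in\Sigma$ such that $(a(v),w,\langle w,\sigma\rangle)\in U$ for at least half of the vectors $w$.

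We claim that $|\Lambda_v|\le4p$. Choose $(w,j)$ uniformly at random. Let $X$ be the number of
$\sigma\in\Lambda_v$ with $\langle w,\sigma\rangle=j$, and let $Y$ be the indicator of
$(a(v),w,j)\in U$. The events $\langle w,\sigma\rangle=j$ have probability $1/p$ and are pairwise
independent. So $X$ has mean $\mu:=|\Lambda_v|/p$ and variance at most $\mu$. The definition of
$\Lambda_v$ gives $\mathbb E[XY]\ge\mu/2$, and lightness gives $\mathbb E[Y]\le1/4$. By the
Cauchy--Schwarz inequality,
\[
 \frac\mu2\le\mu\,\mathbb E[Y]+\mathbb E[(X-\mu)Y]\le\frac\mu4+\frac{\sqrt\mu}2 .
\]
Thus $\mu\le4$, as claimed.

Next, since $|\Sigma|2^{-b}<1$, a random choice shows that there are vectors $w_{v,1},\dots,w_{v,b}$ such
that every $\sigma\in\Sigma\setminus\Lambda_v$ has an index $l$ with
$(a(v),w_{v,l},\langle w_{v,l},\sigma\rangle)\notin U$.

Consider a good random string that reads $v_1,\dots,v_q$. Let $e$ be the set of all vertices
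$(a(v_i),w_{v_i,l},j)$ that are not in $U$. As $U$ is a cover, $e$ is not a hyperedge. So there is an
accepted tuple $(\sigma_1,\dots,\sigma_q)$ with
$(a(v_i),w_{v_i,l},\langle w_{v_i,l},\sigma_i\rangle)\in U$ for all $i$ and $l$. By the choice of the
vectors, $\sigma_i\in\Lambda_{v_i}$ for all $i$.

Now form a proof by choosing the symbol at each position $v$ independently and uniformly from $\Lambda_v$,
and arbitrarily if this set is empty or undefined. It is accepted with probability at least
$\frac12(4p)^{-q}>\eps$. Hence the formula is satisfiable. \qed

\subsection{Remaining parts of Theorems~\ref{thm:stair} and~\ref{thm:convexhard}}\label{app:params}

We combine Lemma~\ref{lem:hyper} with Lemma~\ref{lem:stair} or Lemma~\ref{lem:convexred}, using the same
$p$. A satisfiable formula yields $\OPT\le4$, and an unsatisfiable one yields $\OPT=\Omega(p/q)$. We assume
throughout that the size $\nu$ of the formula is sufficiently large.

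\emph{The running time bound in Theorem~\ref{thm:stair}(i).} Choose a prime $p=O(r)$ for which the gap with
$q=2$ exceeds $r$. Use verifier~(a) with a constant $\eps<\frac12(4p)^{-2}$. As $p$ and $|\Sigma|$ are
constants, we have $M\le\nu^2$ and $|E|\le\nu^4$. So the reduction takes polynomial time and produces
$n\le\nu^{Cr}$ staircases, for an absolute constant $C$. For $c'\le1/(2C)$, an $r$-approximation with the
stated running time would decide \textsc{3Sat} in time $2^{O(\sqrt\nu)}$.

For all other parts we use verifier~(b) and a prime $p$ with $\log\nu\le p\le\nu$. Then $b$ and $\log M$
are $O(\log\nu)$, and both the rank and $\log|E|$ are $O(qp\log\nu)$. Hence the running time of the
reduction, and in particular the number $n$ of regions, is at most some $N$ with
\begin{equation}\label{eq:size}
 \log N=\Theta(qp\log\nu)\ \text{ for staircases},\qquad
 \log N=\Theta(q^2p^4\log^3\nu)\ \text{ for convex regions}.
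\end{equation}
The ratios that we want to exclude are eventually increasing in $n$. So it suffices to show that their
value at $N$ is $o(p/q)$.

\emph{Theorem~\ref{thm:stair}(ii) and the second part of Theorem~\ref{thm:convexhard}.} Let $a$ be a large
constant, and choose a prime $p$ between $(\log\nu)^a$ and $2(\log\nu)^a$. Then $(4p)^q=\nu^{o(1)}$, so
Lemma~\ref{lem:hyper} applies. Since $q\le\log\nu$, the gap is $\Omega((\log\nu)^{a-1})$. By
\eqref{eq:size}, we have $\log N=O((\log\nu)^{a+2})$ for staircases and $\log N=O((\log\nu)^{4a+5})$ for
convex regions. If $a$ is large enough in terms of $\eps$, then the gap exceeds $(\log N)^{1-\eps}$ and
$(\log N)^{1/4-\eps}$, respectively. An algorithm with such a ratio would decide \textsc{3Sat} in time
$N^{O(1)}$, which is quasi-polynomial in $\nu$.

\emph{Theorem~\ref{thm:stair}(iii).} Choose a prime $p$ between $\frac18\nu^{\gamma/(2q)}$ and
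$\frac14\nu^{\gamma/(2q)}$. Then $\log\nu\le p\le\nu^{o(1)}$ and $(4p)^q\le\nu^{\gamma/2}$, so
Lemma~\ref{lem:hyper} applies. We have $\log\nu=\Theta(q\log p)$, and so \eqref{eq:size} gives
$\log N=\Theta(q^2p\log p)$. In particular $\log\log N\ge\log p$ and
$\log\log\log N\ge\log\log p\ge\frac12\log\log\nu$. With $c:=3c_0+1$ we obtain
\[
 \frac{\log N}{\log\log N\cdot(\log\log\log N)^{c}}
 =O\left(\frac{q^2p}{(\log\log\nu)^{c}}\right)=o\left(\frac pq\right).
\]
So a polynomial time algorithm with the stated ratio would decide \textsc{3Sat} in time
$N^{O(1)}=2^{\nu^{o(1)}}$, which contradicts ETH. \qed

\end{document}
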